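\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\iso}{\mathfrak{i}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\spp}{\mathfrak{sp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rep}[1]{\mathbf{#1}}
\newenvironment{pf}{\par\noindent{\sc Proof}: }{\hfill$\Box$\par\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Supergravity Backgrounds with More than 24 Killing Spinors}
\author{Claude}
\date{Autonomous unpublished manuscript}
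\maketitle

\begin{abstract}
We give the local classification of the backgrounds of eleven-dimensional and of (massive) type IIA supergravity which preserve more than three quarters of the supersymmetry. Besides the maximally supersymmetric spaces, each theory has exactly one such background, namely Michelson's plane wave with 26 Killing spinors. In particular, no simply connected background has exactly 25 Killing spinors. The proof rests on normal forms for the skew-adjoint operators which arise from squaring spinors with null Dirac current.
\end{abstract}

\section{Introduction}

The Killing spinors of eleven-dimensional supergravity live on a Lorentzian spin manifold $(M,g)$ with a closed $4$-form $F$. They are the solutions of
\[
\nabla_X\varepsilon=\tfrac1{24}(X\cdot F-3F\cdot X)\cdot\varepsilon\qquad\mbox{for all vector fields }X.
\]
On a Freund--Rubin product this equation reduces to the equations for real and imaginary Killing spinors on the factors. The dimension $N\le 32$ of the solution space measures the supersymmetry of the background. It is a long-standing problem to find the backgrounds for which $N$ is large.

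Those with $N=32$ were classified in \cite{FP03}. Backgrounds with $N=31$ or $N=30$ are locally maximally supersymmetric (\cite{GGPR07}, \cite{GGP10}). For $N>16$ a background is locally homogeneous (\cite{FH12}) and determined by algebraic data at one point (\cite{FS17}, \cite{San19}). The rigidity results available below $30$ need further hypotheses, for instance on the rank of $F$ (\cite{DGS26}). Various plane waves with $18\le N\le24$ are known (\cite{CLP02}, \cite{GH02}), but between $24$ and $32$ only one example has been found. This is the wave with $N=26$ of J.~Michelson \cite{Mic02}, who also checked its uniqueness within two families of symmetric plane waves. Whether other backgrounds with $N=26$ exist, and whether $N=25$ occurs, has remained open. Michelson's wave descends to type IIA supergravity with all its Killing spinors. In that theory $N=31$ was excluded in \cite{BAV06}.

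In this paper we determine all backgrounds with $N>24$ in both theories, where in type IIA a Romans mass is allowed. They turn out to be the maximally supersymmetric spaces and Michelson's waves. The bound $24$ cannot be lowered.

Our use of normal forms parallels an idea of F.~Leitner \cite{Lei03}. He squares an imaginary Killing spinor to a parallel $2$-form on the cone, uses the causality of the Dirac current $\xi$ to restrict the normal form of the corresponding skew-adjoint operator, and reads off the geometry from this normal form. For general $F$ there is no cone, but the pair $(\xi,\nabla\xi)$ which makes up Leitner's $2$-form is still available. We consider it for all Killing spinors whose current at a given point lies on a given null line. Then $\nabla\xi$ induces a skew-adjoint operator on a Euclidean space $\R^9$, and causality becomes the positivity of a bracket on a space of at least nine spinors. The normal forms of these operators leave just two possibilities for the flux along the null line. Varying the line, we recover $F$.

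The restriction to a null line is a pointwise version of the Penrose limit (cf.\ \cite{BFP02}). The algebraic condition that we exploit is a part of the Lie pair condition of \cite{FS17}. Lie superalgebras with a positive bracket are studied in general in \cite{AN15}; we only need Kac's list of simple ones.

Section 2 fixes the notation and contains a comparison principle. In Section 3 we carry out the reduction to a null direction, which leads to the notion of an admissible pair. The normal forms of admissible pairs are found in Section 4 (Theorem \ref{t:normal}). In Section 5 we discuss the backgrounds belonging to each normal form and pass to type IIA. The results are collected in Theorems \ref{t:11} and \ref{t:IIA}.

\section{Basic facts on Killing spinors}

By a \emph{background} we mean a connected, oriented and time-oriented Lorentzian spin manifold $(M,g)$ of dimension $11$ and signature $(-+\dots+)$, together with a closed $4$-form $F$. The field equations will not be needed. We identify vectors with $1$-forms, use the Clifford relation $XX=g(X,X)$, and write $e_{123}$ both for $e_1\wedge e_2\wedge e_3$ and for its Clifford action.

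The real spinor bundle has rank $32$. It carries a parallel symplectic form with $\langle X\varepsilon,\varepsilon'\rangle=-\langle\varepsilon,X\varepsilon'\rangle$. A \emph{Killing spinor} is a solution of
\[
\nabla_X\varepsilon=\beta_X\varepsilon,\qquad \beta_X:=\tfrac1{24}(XF-3FX).
\]
Its \emph{Dirac current} is defined by $g(\xi_\varepsilon,X)=\langle\varepsilon,X\varepsilon\rangle$. Hence
\begin{equation}\label{e:A}
g(\nabla_X\xi_\varepsilon,Y)=2\langle\varepsilon,Y\beta_X\varepsilon\rangle .
\end{equation}

\begin{prop}\label{p:ksa} {\rm (\cite{GP03}, \cite{FMP05})}
The Dirac current of a Killing spinor is a Killing vector field which preserves $F$. The spinorial Lie derivative along it maps Killing spinors to Killing spinors.
\end{prop}

We fix a point $p$. Let $T$ be the tangent space and $\Delta$ the spinor space at $p$. The values of the Killing spinors form a subspace $K\subset\Delta$ of dimension $N$. We set
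\[
\iso:=\{A\in\so(T):\ A\cdot F_p=0,\ AK\subset K\}.
\]
If a linear combination $\xi$ of Dirac currents of Killing spinors vanishes at $p$, then $(\nabla\xi)_p\in\iso$ by Proposition \ref{p:ksa}.

Let $l\in T$ be a non-zero null vector. We choose a null vector $n$ with $g(l,n)=1$ and call $E:=\{l,n\}^\perp\cong l^\perp/\R l$ the \emph{screen}. The space $S=S_l:=\{\chi\in\Delta: l\chi=0\}=l\Delta$ is Lagrangian and is preserved by all vectors in $l^\perp$. Therefore
\begin{equation}\label{e:current}
\langle\chi,X\psi\rangle=g(X,l)\,(\chi,\psi)\quad\mbox{for }\chi,\psi\in S,\qquad\mbox{where }(\chi,\psi):=\langle\chi,n\psi\rangle .
\end{equation}
The space $S\cong\R^{16}$ is an irreducible Clifford module of $E\cong\R^9$. The form $(\cdot,\cdot)$ is symmetric, non-degenerate and $Spin(9)$-invariant, hence definite. We choose the sign of $l$ such that it is positive. Forms on $E$ of degree $0,1,4,5$ act on $S$ symmetrically and those of degree $2,3$ skew-symmetrically. Forms of degree $1,\dots,8$ are traceless.

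\begin{lemma}\label{l:span} {\rm (cf.\ \cite{FH12})}
Let $N>16$. Then the Dirac currents of the elements of $K$ span $T$, and $(M,g,F)$ is locally homogeneous. An element of $\so(T)$ which annihilates $K$ is zero.
\end{lemma}
\begin{pf}
We have $K\cap S_l\neq0$ for every null vector $l$. By (\ref{e:current}), every null line contains a non-zero Dirac current. An element which annihilates $K$ annihilates all these currents.
\end{pf}

We will use the $G_2$-form
\[
\varphi=\varphi_0+\varphi_1,\qquad \varphi_0=e_{123},\qquad\varphi_1=e_{145}+e_{167}+e_{246}-e_{257}-e_{347}-e_{356},
\]
and the $3$-form $\theta_*:=-3\varphi_0+\varphi_1$.

\begin{example}\label{ex}\rm
The following backgrounds are locally symmetric and have parallel $F$.
\begin{enumerate}
\item[a)] Minkowski space, $AdS_7\times S^4$, $AdS_4\times S^7$ and the Kowalski-Glikman wave have $N=32$ (\cite{FP03}). Here $F$ is zero, or decomposable with Euclidean, Lorentzian or degenerate $4$-plane, respectively. As the radii vary, every decomposable $4$-form occurs up to isometry.
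\item[b)] \emph{Michelson's wave} has $N=26$ (\cite{Mic02}). It is given by
\[
g=2dx^+dx^--\Big(\sum_{j=1}^7x_j^2+\tfrac14(x_8^2+x_9^2)\Big)(dx^+)^2+\sum_{j=1}^9dx_j^2,\qquad F=dx^+\wedge\theta_* .
\]
\end{enumerate}
\end{example}

The next statement is a variant of the reconstruction theorem in \cite{FS17}. Note that it requires only an inclusion of the spaces of Killing spinors.

\begin{prop}\label{p:compare}
Let $N>16$, and let $(M',g',F')$ be a locally symmetric background with parallel $F'$. Suppose that an isometry $T\to T_{p'}M'$, covered by an isomorphism of the Clifford modules, maps $F_p$ to $F'_{p'}$ and $K$ into $K'$. Then it is the differential of a local isometry which maps $F$ to $F'$.
\end{prop}
\begin{pf}
We identify the spaces at $p$ and $p'$; the symplectic forms then agree after scaling. An element of $K$ defines a Killing spinor on both manifolds. By (\ref{e:A}), the two Dirac currents have the same value $\xi$ and the same covariant derivative $A$ at the base point.

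For a tensor preserved by a Killing field, the derivative $\nabla_\xi$ is given by the action of $A$. Since $\nabla F'=0$, we get $A\cdot F_p=0$ and hence $\nabla_\xi F=0$ at $p$. By Lemma \ref{l:span}, $\nabla F=0$ at $p$.

The curvature of $\nabla-\beta$ at $p$ is therefore $R(X,Y)+[\beta_X,\beta_Y]$, and similarly at $p'$. Both operators annihilate $K$. So $R_p=R'_{p'}$ by Lemma \ref{l:span}. The argument used for $F$ now gives $\nabla R=0$ at $p$. By local homogeneity $R$ and $F$ are parallel everywhere, and Cartan's theorem on locally symmetric spaces applies.
\end{pf}

\section{The screen of a null direction}

With respect to $l$ and $n$ we decompose
\begin{equation}\label{e:F}
F_p=n\wedge\theta+G+n\wedge l\wedge\eta+l\wedge\theta',\qquad \theta,\theta'\in\Lambda^3E,\quad G\in\Lambda^4E,\quad\eta\in\Lambda^2E .
\end{equation}
Here $\theta=\theta_l$ is the form induced by $\iota_lF$ on $l^\perp/\R l$. A null rotation about $l$ changes $n$ and adds a pair $(y\wedge\theta,-\iota_y\theta)$ to $(G,\eta)$, where $y\in E$ is arbitrary. For $x,y\in E$ we define symmetric operators on $S$ by
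\[
P(x,y):=x\wedge y\wedge\theta+2\,\theta(x,y,\cdot),\qquad Q(x):=x\wedge G+2\,\iota_x\eta .
\]
In an orthonormal basis, with $\theta=\sum\theta_Ie_I$ and $j\neq k$, we have
\begin{equation}\label{e:P}
P_{jk}:=P(e_j,e_k)=\sum_Ic_{jk}^I\,\theta_I\,e_je_ke_I,\qquad c_{jk}^I=1,\,0,\,-2\ \mbox{ for }\ |I\cap\{j,k\}|=0,\,1,\,2 .
\end{equation}

\begin{lemma}\label{l:A}
Let $\varepsilon$ be a Killing spinor with $\chi=\varepsilon(p)\in S$, and let $A=(\nabla\xi_\varepsilon)_p$. Then
\[
Al=0,\qquad 6\,g(Ax,y)=(\chi,P(x,y)\chi),\qquad 6\,g(Ax,n)=-(\chi,Q(x)\chi)\qquad(x,y\in E).
\]
\end{lemma}
\begin{pf}
On $S$ the form $F$ acts as $n\theta+G-\eta$. Hence $\beta_l\chi=\frac1{12}\theta\chi$. Since $\theta$ is skew, (\ref{e:A}) and (\ref{e:current}) give $Al=0$. They also give
\[
12\,g(Ax,y)=\big(\chi,y(x\theta+3\theta x)\chi\big),\qquad 12\,g(Ax,n)=\big(\chi,(x(G-\eta)-3(G-\eta)x)\chi\big).
\]
The symmetric parts of the two operators are $2P(x,y)$ and $-2Q(x)$.
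\end{pf}

Thus every $3$-form $\theta$ on $E$ determines a way of squaring spinors to skew-adjoint operators:
\[
\rho:S^2S\to\so(E)\subset\so(S),\qquad\rho(\chi,\psi):=\sum_{j<k}(\chi,P_{jk}\psi)\,e_je_k .
\]

\begin{definition}
Let $\theta\in\Lambda^3\R^9$, let $W\subset S$ be a subspace, and put $\h:=\{\rho(t):t\in S^2W\mbox{ traceless}\}$. The pair $(\theta,W)$ is called \emph{admissible} if $\dim W\ge9$, $\h\cdot\theta=0$ and $\h W\subset W$.
\end{definition}

\begin{prop}\label{p:adm}
Let $N>24$. For every null vector $l$ the pair $(\theta_l,W_l)$ with $W_l:=K\cap S_l$ is admissible.
\end{prop}
\begin{pf}
Clearly $\dim W_l\ge N-16\geq 9$. A tensor $t\in S^2W_l$ defines a linear combination $\xi_t$ of Dirac currents, and $\xi_t(p)=(\tr t)\,l$. For traceless $t$ the operator $A_t:=(\nabla\xi_t)_p$ therefore lies in $\iso$. It annihilates $l$, so it preserves $\theta_l$ and $W_l$. Null rotations about $l$ act trivially on $l^\perp/\R l$ and on $S_l$. Hence, by Lemma \ref{l:A}, $A_t$ acts on both spaces as a fixed non-zero multiple of $\rho(t)$.
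\end{pf}

We also need to know how $\theta_l$ varies with $l$. For $x\in E$ the vector $l+x-\frac12|x|^2n$ is null, and $y\mapsto y-g(x,y)n$ identifies $E$ isometrically with its screen. By (\ref{e:F}), the $3$-form belonging to this null vector is
\begin{equation}\label{e:vary}
\theta(x)=\theta+(\iota_xG-x\wedge\eta)+\big(x\wedge\iota_x\theta'-\tfrac12|x|^2\theta'\big).
\end{equation}
In the following we count $0$ as a decomposable form.

\begin{lemma}\label{l:dec}
If $\theta_l$ is decomposable for all null vectors $l$, then $F_p$ is decomposable.
\end{lemma}
\begin{pf}
The $4$-forms for which all $\theta_l$ vanish make up a proper invariant subspace of the irreducible module $\Lambda^4T$, so this subspace is zero. We may thus assume that $\theta\ne0$ is a volume form of a $3$-plane $E_0\subset E$. Put $E_1=E_0^\perp$, and let an index $k$ denote the component of a form with $k$ factors in $E_1$. The tangent space at $\theta$ to the cone of decomposable forms consists of the forms whose components of index $2$ and $3$ vanish.

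By (\ref{e:vary}), $\iota_xG-x\wedge\eta$ is tangent for all $x$. For $x\in E_1$ this means $\iota_xG_{k+1}=x\wedge\eta_{k-1}$ for $k=2,3$. We wedge with $x$ and sum over an orthonormal basis of $E_1$. This gives $G_3=G_4=0$, and then $\eta_1=\eta_2=0$. For $x\in E_0$ we now obtain $\iota_xG_2=0$, so $G_2=0$. Consequently $(G,\eta)=(y\wedge\theta,-\iota_y\theta)$ for some $y$, and after a change of $n$ we have $G=\eta=0$.

Then $x\wedge\iota_x\theta'-\frac12|x|^2\theta'$ is tangent for all $x$. Summing over a basis of $E$ shows that $\theta'$ is tangent, and hence so is $x\wedge\iota_x\theta'$. Polarization with $x\in E_1$ and $y\in E_0$ gives $x\wedge\iota_y\theta'_1=0$. So $\theta'=c\theta$ and $F_p=(n+cl)\wedge\theta$.
\end{pf}

\section{Normal forms for admissible pairs}

This section is purely algebraic. We say that a subalgebra of $\so(9)$ \emph{fixes} a space of spinors if it annihilates it. The following consequence of the normal form of skew-adjoint operators will be used throughout.

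\begin{lemma}\label{l:nf}
\begin{enumerate}
\item A subalgebra of $\so(9)$ of rank $1,2,3,4$ fixes a subspace of $S$ of dimension at most $8,4,2,0$, respectively.
\item If $0\neq B\in\so(9)$ has a kernel of dimension $>6$ on $S$, then this kernel has dimension $8$ and all non-zero eigenvalues of $B$ on $S$ have the same modulus.
\end{enumerate}
\end{lemma}
\begin{pf}
The normal form $B=b_1e_{12}+b_2e_{34}+b_3e_{56}+b_4e_{78}$ has the sixteen eigenvalues $i(\pm b_1\pm b_2\pm b_3\pm b_4)$ on $S$. The sign vectors which vanish on an $r$-dimensional torus lie in a subspace of $\R^4$ of dimension $4-r$. On this subspace some $4-r$ of the coordinates are injective. This proves 1.

In 2.\ the kernel has even dimension, hence dimension $8$. If $b_1\ne0$, this forces $|\pm b_2\pm b_3\pm b_4|=|b_1|$ for all signs. So the eigenvalues are $0$ and $\pm2ib_1$.
\end{pf}

Table 1 lists the simple subalgebras of $\so(9)$ of rank $\ge2$ and dimension $\le16$. It is obtained from their real representations of dimension $\le9$. The algebras $\su(m)$ with $m\ge5$ and $\spp(k)$ with $k\ge3$ have no non-trivial real representation of dimension $\le 9$.

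\begin{table}[ht]
\[
\begin{array}{c|l|l}
&E\otimes\C&S\otimes\C\\ \hline
\su(3)&\rep3+\bar{\rep3}+3\cdot\rep1&2\cdot(\rep3+\bar{\rep3})+4\cdot\rep1\\
&\rep8+\rep1&2\cdot\rep8\\
\spp(2)&\rep5+4\cdot\rep1&4\cdot\rep4\\
&2\cdot\rep4+\rep1&2\cdot\rep4+\rep5+3\cdot\rep1\\
\g_2&\rep7+2\cdot\rep1&2\cdot\rep7+2\cdot\rep1\\
\su(4)&\rep6+3\cdot\rep1&2\cdot(\rep4+\bar{\rep4})\\
&\rep4+\bar{\rep4}+\rep1&\rep4+\bar{\rep4}+\rep6+2\cdot\rep1
\end{array}
\]
\caption{Small simple subalgebras of $\so(9)$ acting on vectors and spinors.}
\end{table}

\begin{lemma}\label{l:adj}
Let $\s\subset\so(9)$ be simple. No $\s$-submodule of $S$ of dimension $\ge9$ is the sum of the adjoint module and a trivial module.
\end{lemma}
\begin{pf}
For rank $\ge2$ see Table 1. For $\s=\su(2)$ the trivial part would have dimension $\ge6$, and a non-zero element of $\s$ would have a kernel of dimension $\ge7$. By Lemma \ref{l:nf}, $S$ would then consist of four adjoint and only four trivial summands.
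\end{pf}

We put $\mu(\chi,\psi):=(\chi,\psi)\,\theta+\rho(\chi,\psi)\in\so(S)$ and $|\theta|^2:=\sum\theta_I^2$. The first identity below is the restriction to $S$ of the Jacobi identity in \cite{FMP05}.

\begin{lemma}\label{l:id}
For all $\theta$ and $\chi$ we have
\[
\mu(\chi,\chi)\chi=0\qquad\mbox{and}\qquad\sum_{j<k}P_{jk}^2=25|\theta|^2-2\theta^2 .
\]
\end{lemma}
\begin{pf}
The first identity is equivariant and linear in $\theta$, so let $\theta=e_{123}$. This operator is a complex structure, which we denote by $i$. It commutes with $\so(3)\oplus\so(6)$, and $S=\C^2\otimes\C^4$. We write $\chi$ as a $2\times4$-matrix $X$, and the generators $e_je_k$ of $\so(3)$ and $\so(6)$ as $i\tau$. The operators $\tau$ form orthogonal bases of the traceless Hermitian operators on $\C^2$ and $\C^4$, with $\tau^2=1$. For the factor $\C^q$ we therefore have $\sum(\chi,\tau\chi)\tau\chi=qXX^*X-|X|^2X$. By (\ref{e:P}),
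\[
\rho(\chi,\chi)\chi=-i\big(-2(2XX^*X-|X|^2X)+(4XX^*X-|X|^2X)\big)=-|\chi|^2\theta\chi .
\]

For the second identity note that $e_je_k$ commutes with $e_I$ whenever $c^I_{jk}\ne0$. So the sum equals $-\sum_{I,J}\sigma_{IJ}\theta_I\theta_Je_Ie_J$ with $\sigma_{IJ}=\sum_{j<k}c^I_{jk}c^J_{jk}$. The terms with $|I\cap J|$ even cancel in pairs, as they do in $\theta^2$. Moreover $\sigma_{II}=15+3\cdot4=27$, and $\sigma_{IJ}=6-2-2=2$ for $|I\cap J|=1$. Since $e_I^2=-1$, the sum is $27|\theta|^2-2(\theta^2+|\theta|^2)$.
\end{pf}

From now on $(\theta,W)$ is admissible and $d:=\dim W\geq 9$. By Lemma \ref{l:nf}, $\h$ acts faithfully on $W$.

\begin{lemma}\label{l:h0}
If $\h=0$, then $\theta=0$.
\end{lemma}
\begin{pf}
With respect to $S=W\oplus W^\perp$, each $P_{jk}$ has the block form $\left(\begin{smallmatrix}\lambda&C\\ C^T&C'\end{smallmatrix}\right)$ with a scalar $\lambda$. As $P_{jk}$ is traceless, $\tr C'=-d\lambda$. Since $\dim W^\perp\le d$, this implies $\tr C'^2\ge d\lambda^2$. Hence $\tr P_{jk}^2\le2\tr(\Pi P_{jk}^2)$, where $\Pi$ is the projection onto $W^\perp$.

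The operator $-\theta^2$ is non-negative with trace $16|\theta|^2$, and $\Pi$ has rank $\le7$. Summing over $j<k$, we obtain from Lemma \ref{l:id}
\[
432\,|\theta|^2\le2\,(25\cdot7+32)\,|\theta|^2=414\,|\theta|^2 .
\]
\end{pf}

For a non-zero subspace $U\subset W$ with orthonormal basis $(u_a)$ let
\[
Z_U:=\frac1{\dim U}\sum_a\mu(u_a,u_a).
\]
The difference of two such operators lies in $\h$. The span $\g:=\mu(W,W)$ equals $\R Z_W+\h$.

\begin{lemma}\label{l:super}
The spaces $\h$ and $\g$ are compact Lie algebras with the same simple ideals, and $\g\oplus W$ is a Lie superalgebra with odd bracket $\mu$. If $W=U\oplus U'$ is a $\g$-invariant orthogonal splitting, then
\begin{equation}\label{e:split}
\mu(U,U)\,U'=0\qquad\mbox{and}\qquad\mu(\chi,\psi)\chi=0\quad\mbox{for }\chi\in U,\ \psi\in U'.
\end{equation}
\end{lemma}
\begin{pf}
Since $\h$ preserves $\theta$, the map $\mu$ is $\h$-equivariant. So $\h$ is a subalgebra and commutes with $Z_W$. For a unit spinor $\chi\in W$ write $\mu(\chi,\chi)=Z_W+B$ with $B\in\h$. By Lemma \ref{l:id}, $Z_W\chi=-B\chi\in W$. Hence
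\[
2\mu(Z_W\chi,\chi)=-[B,Z_W+B]=0 .
\]
Thus $Z_W$ preserves $W$, and $\mu$ is $\g$-equivariant on $W$. The remaining Jacobi identity is Lemma \ref{l:id}. Its polarization is $\mu(\chi,\chi)\psi+2\mu(\chi,\psi)\chi=0$. Here the first term lies in $U'$ and the second in $U$, which gives (\ref{e:split}).
\end{pf}

For invariant subspaces $U,U'$ the space $\mu(U,U')$ is an ideal of $\g$, and $Z_U$ is central. For a simple ideal $\s\subset\h$ we call $V:=\s W$ a \emph{block}. Its orthogonal complement $V'$ in $W$ is the subspace fixed by $\s$. Let $\h_V$ be the sum of the simple ideals of $\h$ which act non-trivially on $V$.

\begin{prop}\label{p:block}
For every block $V$ we have $\mu(V,V')=0$ and $\h_VV'=0$, and $V$ is of one of the following types.
\begin{enumerate}
\item[$\bullet$] Type $(m,k)$, where $(m,k)=(2,1),(3,1),(4,1),(2,2),(3,2)$ or $(4,2)$. Here $\h_V=\su(m)\oplus\su(k)$, and $V\otimes\C$ is the sum of $\C^m\otimes\C^k$ and its dual.
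\item[$\bullet$] Type $(C)$. Here $\h_V=\spp(2)$ and $V\otimes\C=2\cdot\C^4$.
\end{enumerate}
For Type $(2,2)$ we have $\g|_V=\h_V|_V$. For Type $(m,1)$ we have $Z_V|_V\ne0$.
\end{prop}
\begin{pf}
The $\s$-module $V\otimes V'$ has no trivial summand, so $\mu(V,V')\subset\s$. Suppose that $f=\mu(\cdot,\psi):V\to\s$ is non-zero for some $\psi\in V'$. Then $f$ is $\s$-equivariant and onto. By (\ref{e:split}), $f(\chi)\chi'=-f(\chi')\chi$. So the kernel of $f$ is fixed by $\s$ and therefore zero. Then $V$ is the adjoint module, contrary to Lemma \ref{l:adj}.

Hence $\g=\mu(V,V)+\mu(V',V')$, where the first ideal fixes $V'$ and the second fixes $V$. It follows that $\h_V\subset\mu(V,V)$ and $\h_VV'=0$.

We claim that the Lie superalgebra $\g|_V\oplus V$ is simple. An ideal with odd part $0$ or $V$ is zero or everything. Suppose that the odd part $U$ is a proper non-zero subspace, and write $V=U\oplus U'$ orthogonally. Then $\mu(U,V)U'\subset U\cap U'=0$, and $\mu(U',U')U=0$. Since $\s$ acts non-trivially on both $U$ and $U'$, it lies in neither of the ideals $\mu(U,V)$ and $\mu(U',U')$. So it does not lie in their sum $\mu(V,V)$, a contradiction.

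The even part is compact and non-abelian, so the superalgebra has no complex structure and its complexification is simple as well. By \cite{Kac77}, a finite-dimensional simple complex Lie superalgebra with non-zero, completely reducible odd part belongs to one of the families
\[
A(m,n),\ B(m,n),\ C(n),\ D(m,n),\ D(2,1;\alpha),\ F(4),\ G(3),\ P(n),\ Q(n).
\]
In our case the odd part has a non-degenerate invariant symmetric form. This excludes $B$, $D$, $D(2,1;\alpha)$, $F(4)$ and $G(3)$, whose odd part is irreducible and symplectic. It also excludes $P(n)$, whose odd part is not self-dual. For $Q(n)$ the odd part is the adjoint module, which is impossible by Lemma \ref{l:adj}. There remain $\mathfrak{sl}(m|k)$ with $m>k$, $\mathfrak{psl}(m|m)$, and $\mathfrak{osp}(2|2k)$ with $k\ge2$. The conditions $\h_V\subset\so(9)$ and $\dim V\le16$ give the list.

The even part of $\mathfrak{psl}(2|2)$ is semisimple. For Type $(m,1)$ the module $V$ is irreducible and $\g|_V$ has a one-dimensional centre. The central component of $\mu$ is a non-zero invariant symmetric form on $V$, hence a multiple of the scalar product. So $Z_V|_V\ne0$.
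\end{pf}

Different blocks are orthogonal by Proposition \ref{p:block}. We obtain
\[
W=W_0\oplus V_1\oplus\dots\oplus V_r ,
\]
where the $V_a$ are the blocks and $W_0$ is the subspace fixed by $[\h,\h]$. We claim that
\begin{equation}\label{e:W0}
\mu(W_0,W_0)\,W=0 .
\end{equation}
Indeed, $W_0$ is an orthogonal sum of $\g$-irreducible spaces of dimension $\le2$. A skew operator on such a space which kills a non-zero vector is zero. Let $\chi$ and $\psi$ be equal, or lie in different summands. In both cases $\mu(\chi,\psi)$ kills $\chi$ and $\psi$, so it vanishes on the summands containing them. By (\ref{e:split}) it vanishes on the rest of $W$ as well. This proves (\ref{e:W0}).

Before stating the classification we describe the model for the exceptional case. Let $\m\cong\su(2)\oplus\su(2)$ be the stabilizer of $\varphi_0$ in $\g_2\subset\so(7)\subset\so(9)$. We label its irreducible modules by their dimensions. Then
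\begin{align*}
E&=\R^3\oplus\R^4\oplus\R^2=(3,1)+(2,2)+2\cdot(1,1),\\
S&=S^-\oplus S^3\oplus S^0=2\cdot(2,2)+2\cdot(3,1)+2\cdot(1,1).
\end{align*}
The space $S^-$ is the $(-1)$-eigenspace of $z=\pm e_{4567}$ for a suitable sign. The $\m$-invariant forms on $\R^7$ of degrees $1$ to $4$ are spanned by $\varphi_0$, $\varphi_1$, $z$ and $*\varphi_1$.

The group $G_2$ fixes $S^0$ pointwise and is transitive on the oriented associative $3$-planes. Hence \emph{the seven monomials of $\varphi$ all act on $S^0$ in the same way, and so do those of $*\varphi$}. Finally, for $\theta=a\varphi_0+b\varphi_1$ the quadratic form $x\mapsto|\iota_x\theta|^2$ has the eigenvalues
\begin{equation}\label{e:eig}
a^2+2b^2\ \mbox{ on }\R^3,\qquad 3b^2\ \mbox{ on }\R^4,\qquad 0\ \mbox{ on }\R^2 .
\end{equation}

\begin{theorem}\label{t:normal}
Let $(\theta,W)$ be admissible. Then either $\theta$ is decomposable, or there is an orthonormal basis of $E$ in which
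\[
\theta=b\,\theta_*\quad(b\ne0),\qquad\h=\m,\qquad S^-\subset W\subset S^-\oplus S^0 .
\]
In the second case we call the pair \emph{exceptional}; it has $\dim W\in\{9,10\}$.
\end{theorem}
\begin{pf}
If there is no block, then $\h=0$ by (\ref{e:W0}), and $\theta=0$ by Lemma \ref{l:h0}. So we assume that a block exists. Then $\theta\neq0$, since otherwise $\rho=0$.

\smallskip
\emph{Case 1: there is a block $V$ of Type $(4,2)$ or $(3,2)$.} In Table 1 the embeddings of $\su(4)$ and $\su(3)$ with an eight-dimensional real summand in $E$ commute with no $\su(2)$. Hence $E=\R^3\oplus\R^6$, and the factor $\su(2)$ is $\so(\R^3)$. For Type $(4,2)$ the only invariant $3$-forms are the multiples of $J:=e_{123}$, and we are done.

For Type $(3,2)$ we have $\theta=aJ+\sigma$, where $\sigma$ is the real part of a $(3,0)$-form on $\R^6=\C^3$. The centralizer of $\h_V$ is $\mathfrak u(1)$. It contains $Z_W-\theta$ and the complement of $\h_V$ in $\h$. Hence
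\[
\rho(W,W)\subset\so(3)\oplus\mathfrak u(3).
\]
The space $V$ is the only $12$-dimensional irreducible summand of $S$, and its commutant is spanned by $1$ and $J$. The operator $\sigma$ commutes with $\h_V$ and anticommutes with $J$, so $\sigma V=0$.

Let $y\in\R^6$ be a unit vector. Since $\dim V>8$, there is a unit spinor $\chi\in V$ with $y\chi=\chi$. It satisfies $(\chi,x\chi)=g(x,y)$ for all $x\in E$. The $2$-form $B=\iota_y\sigma$ has type $(2,0)+(0,2)$, so it is orthogonal to $\rho(\chi,\chi)$. By (\ref{e:P}), $P_{jk}$ is the symmetric part of $e_je_k\theta$ plus $3\,\theta(e_j,e_k,\cdot)$. Therefore
\[
0=\sum_{j<k}B_{jk}(\chi,P_{jk}\chi)=a\,(\chi,BJ\chi)+3\,|\iota_y\sigma|^2 .
\]
The centre of $SU(3)$ acts on $V$ by operators $\cos t+J\sin t$, which commute with $BJ$. The average of $B$ over this centre is zero. Hence $(\chi,BJ\chi)=0$. It follows that $\sigma=0$, and $\theta$ is decomposable.

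\smallskip
\emph{Case 2: there is a block $V$ of Type $(C)$ or $(2,2)$.} Then $\dim V=8$, and we can choose $0\ne\psi\in V'$. The element $-1\in Sp(2)$, respectively each of the elements $(-1,1),(1,-1)\in SU(2)\times SU(2)$, defines an involution $z\in Spin(9)$. It preserves $\theta$ and acts as $-1$ on $V$ and as $+1$ on $V'$. Up to sign, $z$ is a product of four or eight orthonormal vectors. In particular it is traceless. So $V$ is its whole $(-1)$-eigenspace, and $z$ is determined by $V$.

If $P(x,y)$ anticommutes with $z$, it maps $\psi$ into $V$. Since $\mu(V,\psi)=0$, we conclude that
\begin{equation}\label{e:odd}
P(x,y)\psi=0\qquad\mbox{whenever }P(x,y)\mbox{ anticommutes with }z .
\end{equation}
Suppose that $z=\pm e_1\cdots e_8$. Then $\theta=e_9\wedge\omega$ with $\omega\in\Lambda^2\R^8$, and $P(e_9,x)=2\iota_x\omega$ for $x\in\R^8$. Now (\ref{e:odd}) gives $\omega=0$, a contradiction.

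So $z$ acts as $-1$ on a subspace $\R^4\subset E$ and as $+1$ on its complement $\R^5$. As $\spp(2)$ cannot act non-trivially on $\R^4$, the block has Type $(2,2)$. Both central elements act as $-1$ on $\R^4$, so $\R^4=(2,2)$. Let $\Sigma$ be the complex four-dimensional spinor module of $\R^5$. Then
\[
S\otimes\C=(2,1)\otimes\Sigma+(1,2)\otimes\Sigma ,
\]
and $V\otimes\C$ is one of the two summands, say the second. It follows that $\Sigma=2\cdot(2,1)$. From $\Lambda^2\Sigma=\C^5+\C$ we get $\R^5=(3,1)+2\cdot(1,1)$.

Thus, in a suitable basis, $\h_V=\m$, $V=S^-$ and $V'\subset S^0$. In particular $V'=W_0$. By Proposition \ref{p:block} and (\ref{e:W0}), $\g$ acts on $W$ as $\m$ does, so $\h=\m$. By invariance $\theta=a\varphi_0+b\varphi_1$. No monomial of $\varphi$ contains $e_8$, and $e_4$ is missing from $\varphi_0$ and from three monomials of $\varphi_1$. Hence (\ref{e:odd}) gives
\[
0=P_{48}\psi=(a+3b)\,e_4e_8e_{123}\psi ,
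\]
that is, $\theta=b\theta_*$.

\smallskip
\emph{Case 3: all blocks have Type $(m,1)$.} We derive a contradiction from Lemma \ref{l:nf}.

Suppose that $W_0\ne0$, and let $V$ be a block. By (\ref{e:split}) and (\ref{e:W0}), the central element $Z_V-Z_{W_0}\in\h$ is non-zero and fixes $V'$. Together with $\h_V$ it spans an algebra of rank $m$, which fixes a space of dimension $\ge9-2m$. This is impossible for $m=2,3,4$.

So $W_0=0$ and $r\ge2$. If $r\ge3$, then $\h_{V_1}\oplus\h_{V_2}\oplus\R(Z_{V_1}-Z_{V_2})$ has rank $\ge3$ and fixes $V_3$, which is impossible. If $r=2$, we may assume $\dim V_2\ge6$. Each of $\h_{V_1}$, $\h_{V_2}$ fixes the other block, so $\h_{V_1}=\su(2)$ and $\h_{V_2}=\su(3)$. As in Case 1, $\h_{V_1}$ is then $\so(\R^3)$. But this algebra fixes no non-zero spinor.
\end{pf}

\section{Backgrounds with more than 24 Killing spinors}

Let $N>24$. By Proposition \ref{p:adm} and Theorem \ref{t:normal}, every null direction at $p$ is decomposable or exceptional. We treat the two resulting situations in turn and then pass to ten dimensions.

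\subsection{The decomposable type}

\begin{prop}\label{p:I}
If all $\theta_l$ are decomposable, then the background is locally isometric to one of the spaces in Example \ref{ex} a).
\end{prop}
\begin{pf}
By Lemma \ref{l:dec}, $F_p$ is decomposable. So a linear isometry maps it to the $4$-form of one of these spaces. After composing with a reflection which preserves $F_p$, if necessary, this isometry is covered by an isomorphism of the Clifford modules. Since $K'$ is the whole spinor space, Proposition \ref{p:compare} applies.
\end{pf}

\subsection{The exceptional type}

Now let $(\theta_l,W_l)$ be exceptional for some $l$, and write $W=W_l$, $d=\dim W$. The first step shows that the operators $A_t$ from the proof of Proposition \ref{p:adm} are determined by their action on the screen. We denote by $\Delta^-$ the $(-1)$-eigenspace of $z$ in $\Delta$.

\begin{lemma}\label{l:lift}
The vector $n$ can be chosen such that $\m\subset\iso$, where $\m$ acts trivially on $l$ and $n$. For every such choice $A_tn=0$ for all traceless $t\in S^2W$, and $\Delta^-\subset K$.
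\end{lemma}
\begin{pf}
We have $N\le16+d\le26$. So the symplectic complement $K^\perp$ has dimension $\ge6$, whereas
\[
\dim(K^\perp\cap S_l)=\operatorname{codim}(K+S_l)=16+d-N\le1 .
\]
A non-zero infinitesimal null rotation about $l$ acts on $\Delta$ with kernel and image $S_l$. If it preserved $K$, it would map $K^\perp/(K^\perp\cap S_l)$ injectively into $K^\perp\cap S_l$. This is impossible.

Hence $\{A\in\iso:Al=0\}$ maps injectively to $\so(l^\perp/\R l)$. The image contains $\h=\m$. The preimage of $\m$ is semisimple, so it fixes a null vector $n$ with $g(l,n)=1$. It contains all $A_t$ with $t$ traceless.

Finally, $K/W$ is an $\m$-submodule of codimension $\le1$ in $\Delta/S_l\cong S$, and $W\supset S^-$. So $K$ contains the whole isotypic component of type $(2,2)$, which is $\Delta^-$.
\end{pf}

We write $T=L\oplus\R^7$, where $L=\operatorname{span}(l,n,e_8,e_9)$ is the subspace fixed by $\m$. Let $\Delta=\Delta^-\oplus\Delta^3\oplus\Delta^0$ be the isotypic decomposition. The summands have dimensions $16$, $12$ and $4$.

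\begin{prop}\label{p:frame}
After rescaling $l$, the frame $(l,n,e_1,\dots,e_9)$ can be chosen such that
\[
F_p=n\wedge\theta_*\qquad\mbox{and}\qquad K\subset K_*:=\Delta^-\oplus\Delta^0\oplus(\Delta^3\cap S_n).
\]
The space $K_*$ has dimension $26$.
\end{prop}
\begin{pf}
We rescale $l$ and, if necessary, change the signs of $e_1,\dots,e_7$, so that $\theta_l=\theta_*$. Since $F_p$ is $\m$-invariant,
\[
F_p=u\wedge\varphi_0+v\wedge\varphi_1+c_0\,\mathrm{vol}_L+c_1z+c_2*\!\varphi_1,\qquad u,v\in L .
\]

\emph{Step 1: $u=-3v$.} For a null vector $l'\in L$ we have $\theta_{l'}=g(u,l')\varphi_0+g(v,l')\varphi_1$. If $l'$ is close to $l$, this form is not decomposable, so it is exceptional. By (\ref{e:eig}) we get $g(u,l')^2=9\,g(v,l')^2$, and by continuity $g(u+3v,l')=0$. The null vectors close to $l$ span $L$, so $u=-3v$.

We now change $n$ within $L$ so that $v=n+cl$. Then in (\ref{e:F}) we have
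\[
G=c_1z+c_2*\!\varphi_1,\qquad\eta=\pm c_0e_{89},\qquad\theta'=c\,\theta_* .
\]

\emph{Step 2: $c_0=c_1=c_2=0$.} By Lemmas \ref{l:A} and \ref{l:lift}, for each $x$ the bilinear form $(\cdot,Q(x)\,\cdot)$ on $W$ is a multiple of the scalar product.

Choose $0\ne\psi\in W\cap S^0$. The operator $Q(e_4)=c_2\,e_4\wedge*\varphi_1$ anticommutes with $z$, so it maps $\psi$ into $S^-\subset W$. Hence $Q(e_4)\psi=0$. Three monomials of $*\varphi_1$ do not contain $e_4$, so $Q(e_4)\psi=\pm3c_2e_4\psi$. Thus $c_2=0$.

On $S^-$ we now have $Q(e_1)=-c_1e_1$ and $Q(e_8)=\pm2c_0e_9$. The vectors $e_1$ and $e_9$ preserve $S^-$ and anticommute, so neither acts on it as a scalar. Thus $c_1=c_0=0$.

\emph{Step 3: $c=0$.} Write $\theta_*=\theta^\parallel+\theta^\perp$, where $\theta^\parallel=e_1\wedge(-3e_{23}+e_{45}+e_{67})$. By (\ref{e:vary}),
\[
\theta(te_1)=(1+\tfrac12ct^2)\,\theta^\parallel+(1-\tfrac12ct^2)\,\theta^\perp .
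\]
If $c\ne0$, then $2\theta^\parallel$ or $2\theta^\perp$ occurs for a suitable $t$. The non-zero eigenvalues of $x\mapsto|\iota_x\theta|^2$ are $11,9,9,1,1,1,1$ for $\theta^\parallel$, and $2$ with multiplicity six for $\theta^\perp$. So these forms are neither decomposable nor exceptional. Hence $c=0$ and $F_p=n\wedge\theta_*$.

\emph{Step 4: the Killing spinors.} We have $\Delta^3=\Sigma\otimes\R^3$, where $\Sigma=\operatorname{Hom}_\m(\R^3,\Delta)$ is the real four-dimensional Clifford module of $L$. By $\m$-invariance, $K\cap\Delta^3=\Sigma'\otimes\R^3$ for a subspace $\Sigma'$.

The group $SL(2,\C)$ is transitive on $\Sigma\setminus\{0\}$. So every non-zero $s\in\Sigma'$ is annihilated by some non-zero null vector $l'\in L$. The space $W_{l'}$ contains $\Delta^-\cap S_{l'}$ and $s\otimes\R^3$, so it has dimension $\ge11$. By Theorem \ref{t:normal}, $\theta_{l'}=g(n,l')\theta_*$ must be decomposable. This means that $l'$ is a multiple of $n$. Thus $K\cap\Delta^3\subset S_n$, and $\dim K_*=16+4+6$.
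\end{pf}

\begin{prop}\label{p:II}
If some null direction is exceptional, then the background is locally isometric to Michelson's wave.
\end{prop}
\begin{pf}
Michelson's wave has $26$ Killing spinors and its $4$-form is not decomposable. By Lemma \ref{l:dec} it has an exceptional direction, so Proposition \ref{p:frame} applies to it. For dimension reasons $K'=K_*$ there.

We identify the two frames. After replacing $e_9$ by $-e_9$ if necessary, the volume elements act with the same sign, so the identification is covered by an isomorphism of Clifford modules. It maps $F_p$ to $F'_{p'}$ and $K$ into $K'$. Now we apply Proposition \ref{p:compare}.
\end{pf}

\subsection{Type IIA supergravity}

A type IIA background is a connected ten-dimensional Lorentzian spin manifold with a dilaton $\Phi$, a $3$-form $H$ and Ramond--Ramond forms $F_0,F_2,F_4$, which solve the field equations and Bianchi identities. We absorb the factor $e^\Phi$ into the Ramond--Ramond forms. The background is called massive if $F_0\ne0$. Let $\gamma$ be the chirality operator, $\gamma^2=1$. The Killing spinors are the real $32$-component spinor fields annihilated by
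\begin{align*}
\mathcal D_X&=\nabla_X+\tfrac14(\iota_XH)\gamma+\tfrac18(F_0X+F_2X\gamma+F_4X),\\
\mathcal A&=d\Phi+\tfrac12H\gamma+\tfrac14(5F_0+3F_2\gamma+F_4)
\end{align*}
(cf.\ \cite{GGP19}). Their Dirac currents are Killing fields which preserve all the fields (\cite{Tom12}). Consequently the Lie derivatives along them preserve the space of Killing spinors.

\emph{Michelson's IIA wave} has $26$ Killing spinors (\cite{Mic02}). It has constant dilaton, $H=F_0=0$, and
\[
g=2dx^+dx^--\sum_{j=1}^8x_j^2\,(dx^+)^2+\sum_{j=1}^8dx_j^2,\qquad F_4=dx^+\wedge\theta_*,\qquad F_2=\pm dx^+\wedge dx_8 ,
\]
where the sign depends on the orientation.

Let $N>24$. We regard $\gamma$ as an additional unit vector and put $T=T_pM\oplus\R\gamma$. The ten-dimensional Dirac current is the projection of the eleven-dimensional one. As in Lemma \ref{l:span}, the background is locally homogeneous and $\Phi$ is constant. We define $\beta$ by means of $F:=F_4-H\wedge\gamma$. Expanding $\mathcal D_X-\frac16X\mathcal A$ and $\gamma\mathcal A$, we find that the Killing spinor equations become
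\begin{equation}\label{e:IIA}
\nabla_X\varepsilon=\big(\beta_X+\tfrac14(\iota_XF_2)\gamma+\tfrac1{12}F_0X\big)\varepsilon,\qquad\big(\beta_\gamma-\tfrac14F_2-\tfrac5{12}F_0\gamma\big)\varepsilon=0 .
\end{equation}
Now $\iso\subset\so(T_pM)$ denotes the stabilizer of $K$ and of all the fields. We take $l$ and $n$ in $T_pM$, so that $\gamma\in E$. Let $f\in E\cap\gamma^\perp$ be the screen component of $\iota_lF_2$.

\begin{lemma}\label{l:IIA}
For every null vector $l\in T_pM$, either $\theta_l=0$ and $f=0$, or $(\theta_l,W_l)$ is exceptional and $\iota_\gamma\theta_l=0$.
\end{lemma}
\begin{pf}
We repeat the computation of Lemma \ref{l:A} with (\ref{e:IIA}), for $x,y\in E\cap\gamma^\perp$. The term with $F_2$ contributes only expressions $(\chi,w\gamma\chi)$ with $w\in E\cap\gamma^\perp$, and these vanish. The term with $F_0$ contributes only to the last formula. So the first two formulas of Lemma \ref{l:A} remain true, and the third becomes
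\begin{equation}\label{e:QIIA}
6\,g(Ax,n)=-\big(\chi,(Q(x)-F_0x)\chi\big).
\end{equation}
The component in $nS_l$ of the algebraic equation in (\ref{e:IIA}) is
\begin{equation}\label{e:dil}
(\gamma\theta+3\theta\gamma+6f)\chi=0\qquad\mbox{for }\chi\in W_l .
\end{equation}
Pairing with $y\chi$ gives $(\chi,P(\gamma,y)\chi)=-3\,g(f,y)|\chi|^2$. Hence, for traceless $t$, the operator $\rho(t)$ annihilates $\gamma$, and a fixed multiple of it is the screen part of $A_t\in\iso$. As in Proposition \ref{p:adm}, the pair $(\theta_l,W_l)$ is admissible.

If the pair is exceptional, then $\gamma$ is fixed by $\h=\m$. So $\gamma\in\R^2$ and $\iota_\gamma\theta_l=0$. If $\theta_l=0$, then $f=0$ by (\ref{e:dil}).

It remains to exclude a non-zero decomposable $\theta$, which we may normalize to $|\theta|=1$. Let $\gamma'$ be the component of $\gamma$ in the $3$-plane of $\theta$, and $\gamma''=\gamma-\gamma'$. Then $\gamma\theta+3\theta\gamma=y\theta$ with $y=4\gamma'-2\gamma''\ne0$. By (\ref{e:dil}), the operator $O=-6\,\theta^{-1}y^{-1}f$ is the identity on $W_l$. It is a product of vectors, hence a multiple of an orthogonal map of $S$, and so it is orthogonal. Thus $\tr O\ge9-7>0$. But $O$ is a sum of forms of degree $1$, $3$ and $5$, so it is traceless. This is a contradiction.
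\end{pf}

\begin{prop}\label{p:mass}
We have $H=0$ and $F_0=0$. If there is no exceptional direction, then all fluxes vanish and the metric is flat.
\end{prop}
\begin{pf}
By Lemma \ref{l:IIA}, $\iota_lH$ vanishes on the screen for every null vector $l$. As $\Lambda^3T_pM$ is irreducible, $H=0$. If there is no exceptional direction, then $F_4=F_2=0$ for the same reason, and $\mathcal A\varepsilon=0$ gives $F_0=0$. By homogeneity this holds everywhere. The Killing spinors are then parallel, and the curvature vanishes as in Lemma \ref{l:span}.

Now let $l$ be exceptional. The proof of Lemma \ref{l:lift} applies unchanged, with $n\in T_pM$. Let $c$ be the coefficient of $z$ in $F_4$, which is also its coefficient in $G$. Since $\mathcal A$ vanishes on $\Delta^-\subset K$,
\[
0=\tr_\Delta\big(\mathcal A(1-z)\big)=8\,(5F_0-c).
\]
On the other hand, by (\ref{e:QIIA}) and Lemma \ref{l:lift}, the form defined by $Q(e_1)-F_0e_1$ on $S^-$ is a multiple of the scalar product. The vector $e_1$ preserves $S^-$ and is traceless there. Hence
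\[
0=\tr_S\big(e_1(Q(e_1)-F_0e_1)(1-z)\big)=-16\,(c+F_0).
\]
The two equations give $F_0=0$.
\end{pf}

\begin{prop}\label{p:IIAwave}
If there is an exceptional direction, then the background is locally isometric to Michelson's IIA wave, up to the constant value of the dilaton.
\end{prop}
\begin{pf}
By Proposition \ref{p:mass} and the Bianchi identities, $F_2$ and $F_4$ are closed. Locally we write $F_2=-d\alpha$ and form the Kaluza--Klein lift with metric $g+(dw+\alpha)^2$ and $4$-form $F=F_4$. The equations (\ref{e:IIA}) say that the IIA Killing spinors are the $w$-independent Killing spinors of the lift. Here $\gamma=\partial_w$ is a unit Killing field with $\nabla\gamma=-\frac12F_2$.

We apply Proposition \ref{p:frame} to the lift, starting from an exceptional $l\perp\gamma$. Then $F_p=n\wedge\theta_*$ and $K\subset K_*$. From $\iota_\gamma F=0$ we get $\gamma\perp n$ and $\gamma\in\operatorname{span}(e_8,e_9)$. So we may take $e_8=\gamma$ and keep the sign of $e_9$ at our disposal. The same holds for the lift of Michelson's IIA wave, where $K'=K_*$.

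By the proof of Proposition \ref{p:II}, the identification of the two frames extends to a local isometry of the lifts. At the base point it identifies $\gamma$ with $\gamma'$. By (\ref{e:IIA}), the difference $F_2-F_2'$ annihilates $K$, so it vanishes by Lemma \ref{l:span}. The Killing fields $\gamma$ and $\gamma'$ thus have the same $1$-jet and coincide. Hence the isometry descends to ten dimensions.
\end{pf}

Propositions \ref{p:I}, \ref{p:II}, \ref{p:mass} and \ref{p:IIAwave} together give the classification. For the count of Killing spinors we add one observation. On a simply connected space which is locally isometric to one of the models, the local Killing spinors form a local system of constant rank, so they extend globally.

\begin{theorem}\label{t:11}
Let $(M,g,F)$ be an eleven-dimensional background with more than $24$ linearly independent Killing spinors. Then exactly one of the following holds.
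\begin{enumerate}
\item $F$ is decomposable, and the background is locally isometric to Minkowski space, $AdS_4\times S^7$, $AdS_7\times S^4$ or the Kowalski-Glikman wave.
\item $F$ is not decomposable, and the background is locally isometric to Michelson's wave.
\end{enumerate}
If $M$ is simply connected, then $N=32$ in the first case and $N=26$ in the second.
\end{theorem}

\begin{theorem}\label{t:IIA}
A background of massless or massive type IIA supergravity with more than $24$ linearly independent Killing spinors has constant dilaton and $H=F_0=0$. Either it is flat with vanishing fluxes, or it is locally isometric to Michelson's IIA wave, up to the value of the dilaton. If it is simply connected, then $N=32$ or $N=26$, respectively. In particular, a massive background has at most $24$ Killing spinors.
\end{theorem}

\begin{remark}\rm
\begin{enumerate}
\item Both lists become incomplete at $N=24$. In eleven dimensions there are further plane waves with $24$ Killing spinors (\cite{CLP02}, \cite{GH02}), and in type IIA there is $AdS_4\times\C P^3$. Our argument stops at the same place: for $\dim W=8$ the algebra $\h$ need not act faithfully on $W$ by Lemma \ref{l:nf} alone, and the inequality in Lemma \ref{l:h0} gives no contradiction. We do not classify the backgrounds with $N=24$.
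\item The theorems are local. They determine the geometry of a background which is not simply connected, but we have not examined which discrete quotients of the models keep more than $24$ Killing spinors.
\end{enumerate}
\end{remark}

\end{document}
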